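\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=2.6cm]{geometry}
\allowdisplaybreaks
\newtheorem{theorem}{THEOREM}[section]
\newtheorem{lem}[theorem]{LEMMA}
\newtheorem{defn}[theorem]{DEFINITION}
\newtheorem{prop}[theorem]{PROPOSITION}
\newtheorem{corollary}[theorem]{COROLLARY}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\T}{\mathbb T}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Stabilization of quasilinear systems with $F$-equivalence]
{Rapid and finite-time stabilization of general quasilinear systems with $F$-equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider symmetrizable quasilinear systems with a skew-adjoint linearization at the origin. We show that exact controllability of this single linear system suffices to stabilize the nonlinear system locally at a doubly exponential rate. If the double logarithm of the control cost is integrable, we obtain stabilization and local exact controllability in any prescribed time. The feedback is explicit, linear, of finite rank and piecewise constant in time. The loss of regularity is arbitrarily small, and there is none under the spectral assumptions of Fredholm backstepping. An example shows that a time-invariant bounded linear feedback cannot work in general. As applications, we control the full two-dimensional gravity-capillary water waves with two scalar inputs, and quasilinear Schr\"odinger equations on tori without the geometric control condition.
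\end{abstract}
\maketitle

\section{Introduction}

Most feedback laws are designed on a linear model and then used on a nonlinear system. For ordinary differential equations and semilinear PDEs, Duhamel's formula justifies this near an equilibrium. In a quasilinear PDE the nonlinearity contains as many derivatives as the linear part. Without parabolic smoothing it is not a perturbation, however small the solution is, and linear stability may fail to carry over \cite{CN15}.

In abstract terms, we are given a system
\begin{equation}\label{sys}
\partial_t u=F(u)+Bw(t),\qquad F(0)=0,\quad DF(0)=A,
\end{equation}
where $B$ may be unbounded and $w$ may have finitely many components. We look for a feedback under which small solutions decay faster than any given exponential (\emph{rapid stabilization}), or vanish at a given time (\emph{finite-time stabilization}). For linear systems, Gramian feedbacks give rapid stabilization under exact controllability \cite{Sle,Kom97,Urq}. See \cite{Ng1,Ng2} for semilinear and finite-time versions.

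The \emph{$F$-equivalence} approach asks for a feedback $K$ and an isomorphism that conjugates $A+BK$ to a simple stable operator. It originates in \cite{Bru} and, for PDEs, in the Fredholm transformations of Coron and L\"u \cite{CL}. Gagnon, Hayat, Xiang and Zhang \cite{GHXZ} treated skew-adjoint operators of order $\alpha>1$, and stabilized the \emph{linearized} water waves with two scalar controls. Hayat and Loko \cite{HL} extended the theory to operators with a Riesz basis of eigenvectors, and quantitative estimates are given in \cite{GHMXZ}. Boulard and Hayat \cite{BH} reached quasilinear \emph{parabolic} equations. In \cite[Section 6]{HL}, Hayat and Loko ask whether their results extend to quasilinear systems, for which no general stabilization method was available. They also ask what can be done, outside the parabolic case, with a feedback built from finitely many modes.

The same obstacle is well known for controllability. The usual remedies are Nash--Moser or quasilinear iteration schemes \cite[Section 4.2]{Cor}. They require the controllability of a whole family of time-dependent linear systems close to $(A,B)$, which is proved equation by equation. This was done for water waves by Alazard, Baldi and Han-Kwan \cite{ABH} and by Zhu \cite{Zhu}, and for quasilinear KdV and Schr\"odinger equations in \cite{BFH,BHM,IN}. See \cite{WY,HP} for recent results on related free-boundary problems. In \cite{ABH,Zhu,BFH,BHM,IN} the control is an arbitrary function on a region satisfying the geometric control condition, a property that survives small changes of the principal symbol. For finitely many inputs, or without geometric control, the nearby systems need not be controllable.

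In this paper we show that they are not needed. For symmetrizable quasilinear systems with $A$ skew-adjoint, exact controllability of $(A,B)$ alone gives doubly exponential stabilization. A very weak bound on the cost of fast controls then gives finite-time stabilization and local exact controllability (Theorem \ref{th1}, Corollary \ref{cor:exact}). Under the spectral assumptions of \cite{GHXZ,HL} this holds with no loss of regularity (Theorem \ref{th2}). At each time the feedback is an $F$-equivalence feedback built from finitely many modes. Its gain changes in time, and Proposition \ref{prop:counter} shows that a constant gain cannot work in general.

\section{Notation and assumptions}

\noindent\textbf{Notation}\;\; We write $\lesssim$ for an inequality up to a constant and $\simeq$ for a two-sided one. Let $X$ and $\cU$ be separable Hilbert spaces, real or complex, and let $A$ be skew-adjoint on $X$ with compact resolvent. For $p\in\mathbb R$, $X_p$ is the space with norm
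\[
\|z\|_p=\|(1-A)^pz\|=\|\langle A\rangle^pz\|,\qquad \langle A\rangle=(1-A^2)^{1/2}.
\]
Thus $X_0=X$ and $X_1=D(A)$. The spectral projector $\Pi_N$ on $\{\langle A\rangle\le N\}$ has finite rank, and
\begin{equation}\label{bern}
\|\Pi_Nz\|_{p+q}\le N^q\|z\|_p,\qquad \|(1-\Pi_N)z\|_p\le N^{-q}\|z\|_{p+q}\qquad(q\ge0).
\end{equation}
Nonlinear maps are differentiated in the real sense. The operators $\cA(u)$ and $\Sigma(u)$ below need only be real-linear.

\medskip
\noindent\textbf{Assumptions}\;\; We fix exponents
\begin{equation}\label{expo}
0\le b<\tfrac12,\qquad r,\rho\in(b,1-b),\qquad L:=r+\rho>1,\qquad r'\in[0,r].
\end{equation}
Every $r\in(b,1-b)$ admits such a $\rho$. The state space is $X_r$, and $X_{-\rho}$ is an auxiliary weak space.
\begin{itemize}
\item[$(A_1)$] $B\in\cL(\cU,X_{-b})$ is admissible: $\int_0^1\|B^*e^{tA}z\|^2dt\lesssim\|z\|^2$ for $z\in X_1$.
\item[$(A_2)$] $F$ is $C^2$ from a neighborhood of $0$ in $X_{-\rho}$ to $X_{-\rho-1}$, with $F(0)=0$ and $DF(0)=A$.
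\item[$(A_3)$] On a neighborhood of $0$ in $X_{-\rho}$ there are $C^1$ maps $\cA$, with values in $\cL(X_{r+1},X_r)\cap\cL(X_r,X_{r-1})$, and $\Sigma$, with values in the bounded symmetric operators of $X_r$. They satisfy $\cA(0)=A$, $\Sigma(0)=I$ and
\[
|\re\langle\Sigma(u)\cA(u)y,y\rangle_r|\lesssim\|y\|_r^2\qquad(y\in X_{r+1}).
\]
Moreover, for some $d_0>0$, the remainder $f(u):=F(u)-\cA(u)u$ satisfies
\[
\|f(u)\|_r\lesssim\|u\|_r\qquad\text{on }\cO:=\{u\in X_r:\|u\|_{r'}<d_0\}.
\]
\end{itemize}
Assumption $(A_2)$ allows a nonlinearity of the same order as $A$. Assumption $(A_3)$ is the usual symmetrizability behind the energy estimate for the \emph{uncontrolled} equation, and it remains true if $r'\le r$ is increased. Neither assumption involves $B$. We fix a small ball $\mathcal B$ around $0$ in $X_{-\rho}$ on which the derivatives above are bounded and $\cA(u)-A$, $\Sigma(u)-I$ have norm at most $1/2$. We decrease $d_0$ so that $\cO\subset\mathcal B$.

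The \emph{control cost} $\cC(T)\in(0,\infty]$ is the best constant in
\[
\|z\|^2\le\cC(T)^2\int_0^T\|B^*e^{tA}z\|^2dt .
\]
It is nonincreasing in $T$, and it is finite if and only if $(A,B)$ is exactly controllable in $X$ in time $T$. Our second theorem uses the following condition, read in the complexification if $X$ is real.
\begin{itemize}
\item[$(A_4)$] There is $\alpha>1$ such that the distinct eigenvalues $(i\omega_n)_{n\ge1}$ of $A$ satisfy
\[
1+|\omega_n|\simeq n^\alpha,\qquad|\omega_n-\omega_p|\gtrsim n^{\alpha-1}|n-p|.
\]
Moreover $B\in\cL(\cU,X_{-1})$, $\|B^*z\|\simeq\|z\|$ for all eigenvectors $z$ of $A$, and $b>1/(2\alpha)$.
\end{itemize}

A \emph{solution} of \eqref{sys} is a function with values in $\cO$, continuous in $X_r$ and locally Lipschitz in $X_{r-1}$, that satisfies the equation almost everywhere. We neither assume nor use uniqueness: we prove that solutions exist and that all of them obey the stated estimates.

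For $\lambda\ge1$ and $N\ge1$, set
\begin{equation}\label{K}
G=\int_0^\infty e^{-\lambda t}e^{-tA}BB^*e^{tA}dt,\qquad Q=\Pi_NG\Pi_N,\qquad K_{\lambda,N}=-B^*Q^{-1}\Pi_N .
\end{equation}
Here $Q$ is inverted on the range of $\Pi_N$, which is possible under exact controllability. If $P_n$ is the spectral projector of the eigenvalue $i\omega_n$, then
\begin{equation}\label{entries}
P_nGP_p=\frac{P_nBB^*P_p}{\lambda+i(\omega_n-\omega_p)}.
\end{equation}
So $K_{\lambda,N}$ is obtained by inverting an explicit finite matrix.

\begin{defn}
Let $T\in(0,\infty]$. A \emph{switched feedback} on $[0,T)$ is a law $w(t)=K_{\lambda_n,N_n}u(t)$ for $t\in[t_n,t_{n+1})$, where $0=t_0<t_1<\cdots\to T$ and the sequences $t_n,\lambda_n,N_n$ do not depend on the solution.
\end{defn}

\section{Main results}

\begin{theorem}\label{th1}
Assume $(A_1)$--$(A_3)$ with $r'<r$.
\begin{itemize}
\item[(i)] Suppose that $(A,B)$ is exactly controllable in some time. Then there are a switched feedback on $[0,\infty)$ and $\varepsilon_0,c,C>0$ with the following property. If $\|u_0\|_r\le\varepsilon_0$, the closed-loop system has a solution with $u(0)=u_0$. Every maximal solution is global, and
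\begin{equation}\label{dexp}
\|u(t)\|_{r'}+\|w(t)\|\le C\exp(-e^{ct})\|u_0\|_r\qquad(t\ge0).
\end{equation}
\item[(ii)] Suppose that
\begin{equation}\label{loglog}
\int_0^1\log\log\big(e+\cC(t)\big)\,dt<\infty .
\end{equation}
Then for every $T>0$ there are a switched feedback on $[0,T)$ and $\varepsilon_0,C>0$ with the following property. If $\|u_0\|_r\le\varepsilon_0$, the closed-loop system has a solution with $u(0)=u_0$. Every maximal solution is defined on $[0,T)$, and
\begin{equation}\label{ft}
\|u(t)\|_{r'}+\|w(t)\|\le C\|u_0\|_r,\qquad\lim_{t\to T}\big(\|u(t)\|_{r'}+\|w(t)\|\big)=0.
\end{equation}
\end{itemize}
\end{theorem}

Condition \eqref{loglog} allows $\cC(t)=\exp(t^{-p})$ for every $p$, and even $\exp\exp(t^{-p})$ for $p<1$. The loss $r-r'$ is as small as we wish. In the setting of Fredholm backstepping it disappears.

\begin{theorem}\label{th2}
Assume $(A_2)$--$(A_4)$ with $r'=r$. Then the conclusion of Theorem \ref{th1}(ii) holds with $r'=r$.
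\end{theorem}

In particular, after extension by $0$, these solutions satisfy $\|u(t)\|_r\le C_\nu e^{-\nu t}\|u_0\|_r$ for every $\nu>0$.

\begin{corollary}[Exact controllability]\label{cor:exact}
Under the assumptions of Theorem \ref{th1}(ii) or Theorem \ref{th2}, let $T>0$. Any two sufficiently small states $u_0,u_1\in X_r$ are joined by a trajectory $u\in C^0([0,T];X_{r'})$ of \eqref{sys}, with $\|w\|_{L^\infty(0,T;\cU)}\lesssim\|u_0\|_r+\|u_1\|_r$.
\end{corollary}

The switching can also be driven by the state, so that the law does not refer to a clock.

\begin{corollary}[Finite-time stability]\label{cor:auto}
Under the assumptions of Theorem \ref{th2}, there are $c>0$ and functions $\lambda(\varepsilon)$, $N(\varepsilon)$, $\tau(\varepsilon)$ with the following property. Repeat this rule while $u\neq0$: measure $\varepsilon=\|u\|_{-\rho}$, then apply $w=K_{\lambda(\varepsilon),N(\varepsilon)}u$ for a time $\tau(\varepsilon)$. For small $u_0\in X_r$, every maximal solution satisfies $\|u(t)\|_r\lesssim\|u_0\|_r^c$ and tends to $0$ in $X_r$ in a finite time. This time tends to $0$ with $\|u_0\|_r$.
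\end{corollary}

On the other hand, the linear statements of \cite{GHXZ,HL} do not extend verbatim.

\begin{prop}\label{prop:counter}
There is a system satisfying the assumptions of Theorem \ref{th2}, with $\cU=\mathbb C$, simple eigenvalues and $\alpha=3/2$, that no complex-linear feedback $K\in\cL(X_r,\mathbb C)$ makes locally exponentially stable in $X_r$.
\end{prop}

\subsection{Link with controllability and existing conditions}

For simple eigenvalues, $(A_4)$ is the hypothesis of \cite[Theorem 3.1]{HL} with imaginary spectrum and $\gamma=0$. Indeed, a Riesz basis is orthonormal for an equivalent inner product. The space $\mathcal H^\sigma$ of that paper is $X_{\sigma/\alpha}$. Theorem \ref{th2} covers $\sigma\in(1/2,\alpha-1/2)$, which is the part of the linear range where the feedback of \cite{HL} is bounded.

Corollary \ref{cor:exact} is the classical linear test, proved here in the presence of a loss of derivatives. We assume neither the controllability of $(\cA(u),B)$ nor the admissibility of $B$ for $\cA(u)$ when $u\ne0$. The example of Proposition \ref{prop:counter} exploits precisely a failure of the former.

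\subsection{Application to water waves with two scalar controls}

On $\T=\mathbb R/2\pi\mathbb Z$, with gravity $g>0$, surface tension $\kappa>0$ and depth $h\in(0,\infty]$, consider
\begin{equation}\label{ww}
\left\{\begin{aligned}
\partial_t\eta&=\mathcal G(\eta)\psi,\\
\partial_t\psi&=-g\eta+\kappa\,\partial_x\frac{\eta_x}{\sqrt{1+\eta_x^2}}-\frac{\psi_x^2}{2}+\frac{(\mathcal G(\eta)\psi+\eta_x\psi_x)^2}{2(1+\eta_x^2)}+w_1(t)\phi_1(x)+w_2(t)\phi_2(x).
\end{aligned}\right.
\end{equation}
Here $\mathcal G(\eta)$ is the Dirichlet--Neumann operator, $\phi_1,\phi_2$ are fixed real pressure profiles, and $w(t)\in\mathbb R^2$. The elevation $\eta$ has zero mean. The potential $\psi$ is taken modulo constants and normalized to have zero mean. Let $\cX^s$ be the space of real zero-mean pairs in $H^{s+1/2}\times H^s$.

\begin{corollary}\label{cor:ww}
Let $\beta$ be sufficiently large and $s\in(\beta+1/2,\beta+1)$. Assume that the $2\times2$ matrices $n^\beta\big(\widehat{\phi_j}(\pm n)\big)_{j,\pm}$, $n\ge1$, and their inverses are uniformly bounded. Then Theorem \ref{th2} and Corollaries \ref{cor:exact} and \ref{cor:auto} apply to \eqref{ww} with $X_r=\cX^s$. In particular, \eqref{ww} is locally stabilizable and locally exactly controllable in $\cX^s$ in any time $T>0$. Such profiles exist with support in any given open interval.
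\end{corollary}

This is the nonlinear counterpart of the result of \cite{GHXZ}. The controllability theorems of \cite{ABH,Zhu} and the damping results of \cite{Al,DZ} use a pressure that ranges over an infinite-dimensional space.

\subsection{Application to quasilinear Schr\"odinger equations}

Let $H(u,\nabla u)$ be a smooth real function that vanishes at $0$ with its derivatives of order at most two. For a multi-index $|j|\le1$, let $H_j$ be its gradient with respect to $\partial^ju\in\mathbb C\simeq\mathbb R^2$. On $\T^d$, with a real function $\chi\in C^\infty(\T^d)$, consider
\begin{equation}\label{nls}
\partial_tu=i\Delta u-i\sum_{|j|\le1}(-\partial)^jH_j(u,\nabla u)+\chi w .
\end{equation}

\begin{corollary}\label{cor:nls}
Let $s>4+d/2$ be an odd integer and $s'\in[s-1,s)$. For every $\chi\not\equiv0$, Theorem \ref{th1}(i) applies to \eqref{nls} with $X_r=H^s$, $X_{r'}=H^{s'}$ and $\cU=H^{s-1}$. If $\{\chi\ne0\}$ contains a strip $I\times\T^{d-1}$, where $I$ is a nonempty open interval, then Theorem \ref{th1}(ii) and Corollary \ref{cor:exact} also apply.
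\end{corollary}

Exact controllability for equations of this type was known on the circle \cite{BHM} and under geometric control \cite{IN}. That condition fails for a narrow strip when $d\ge2$.

\section{Strategy and outline}

\noindent\textbf{Principle of the approach.} The feedback $K_{\lambda,N}$ makes the linearized system equivalent to $\partial_tv=(A-\lambda\Pi_N)v$, both in $X_r$ and in $X_{-\rho}$. These two spaces are $L>1$ units apart, whereas the nonlinearity loses only one unit.

Suppose that $u$ has size $\varepsilon$ in $X_{-\rho}$ and size about $1$ in $X_r$. The nonlinear terms below the frequency $N$ have size $N^{L+1}\varepsilon^2$ in $X_r$. The modes above $N$ have size $N^{-L}$ in $X_{-\rho}$. Because $L>1$, we can choose $N$ so that
\[
N^{L+1}\varepsilon^2\ll1\qquad\text{and}\qquad N^{-L}\ll\varepsilon .
\]
The low modes then follow the linear dynamics and are damped. The high modes are left uncontrolled, and the symmetrizer keeps them bounded. After one interval $\varepsilon$ has become $\varepsilon^{1+\delta}$, and we start again with a larger $N$. Each mode is thus controlled only once the solution is so small that this mode no longer feels the nonlinearity.

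Several ingredients are borrowed. The feedback is a truncation of the Gramian feedback of \cite{Urq}, and a target that shifts finitely many modes appears in \cite{BH}. Growing frequency cut-offs on successive time intervals go back to \cite{LR}, and growing gains to \cite{CN17}. Superlinear convergence along successive time intervals is used in \cite{ACU} for bilinear parabolic systems. The balance between smoothing and superlinear convergence is that of Nash and Moser \cite{Mos}. Here this iteration runs in physical time, which is why it only needs the linearization at $0$.

\medskip
\noindent\textbf{Outline of the proof.}
\begin{enumerate}
\item Bound the $F$-equivalence in $X_r$ and $X_{-\rho}$, uniformly in $N$.
\item Solve the linear equation $\partial_ty=\cA(u(t))y$.
\item Estimate the closed-loop system on one switching interval.
\item Construct and continue solutions.
\item Iterate to prove Theorem \ref{th1}.
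\item Under $(A_4)$, bound the cost and show that $G$ is diagonal up to a smoothing operator.
\item Remove the loss of regularity.
\end{enumerate}
Proposition \ref{prop:counter} and the applications are proved in the Appendix.

\section{Proof of Theorems \ref{th1} and \ref{th2}}

\subsection{Step 1: an $F$-equivalence with uniform bounds}

Write $\Pi=\Pi_N$. By $(A_1)$, $\|G\|_{\cL(X)}\lesssim1$. An integration by parts in \eqref{K} gives
\begin{equation}\label{lyap}
G(A-\lambda)=AG-BB^*\ \text{ in }\cL(X_1,X_{-1}),\qquad Q(A-\lambda)=AQ-\Pi BB^*\Pi .
\end{equation}
Consequently $S=G\Pi+(1-\Pi)$ satisfies $(A+BK_{\lambda,N})S=S(A-\lambda\Pi)$. This operator is block triangular with diagonal blocks $Q$ and $I$, so it is invertible whenever $Q$ is. It is the announced $F$-equivalence.

\begin{lem}\label{lem:G}
There is $C_1\ge1$ with the following property. If $G\ge\gamma I$ with $\gamma\in(0,1]$, then the norms of $G$, $Q$ and $Q^{-1}\Pi$ in $\cL(X_r)$ and $\cL(X_{-\rho})$ are at most $C_1(\lambda/\gamma)^{C_1}$, for all $N$.
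\end{lem}

\begin{proof}
Let $p\in\{r,\rho\}$ and $\Lambda=1-A$, and work on the finite-dimensional range of $\Pi$. By \eqref{lyap}, $[\Lambda,Q]=\lambda Q-\Pi BB^*\Pi$ has norm $O(\lambda)$ in $\cL(X_b,X_{-b})$. The integral formula for fractional powers gives
\[
[\Lambda^p,Q]=\frac{\sin\pi p}{\pi}\int_0^\infty\xi^p(\xi+\Lambda)^{-1}[\Lambda,Q](\xi+\Lambda)^{-1}d\xi .
\]
The resolvent has norm at most $(1+\xi)^{-1}$ on $X_b$, and at most $(1+\xi)^{b-1}$ from $X_{-b}$ to $X$. Since $p<1-b$, it follows that $\|[\Lambda^p,Q]z\|\lesssim\lambda\|z\|_b$. Hence $\|Qz\|_p\lesssim\lambda\|z\|_p$, and letting $N\to\infty$ gives the same bound for $G$.

Next, $\|z\|\le\gamma^{-1}\|Qz\|_p$. By interpolation,
\[
\gamma\|z\|_p\le\|Q\Lambda^pz\|\le\|Qz\|_p+C\lambda\big(\gamma^{-1}\|Qz\|_p\big)^{1-b/p}\|z\|_p^{b/p}.
\]
Since $b<p$, Young's inequality gives the bound for $Q^{-1}$ on $X_p$. The operators are self-adjoint in $X$, so the bounds on $X_{-\rho}$ follow by duality.
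\end{proof}

\subsection{Step 2: the linear equation with variable coefficients}

\begin{lem}\label{lem:kato}
Let $\bar u:[0,t_*]\to\mathcal B$ be $M$-Lipschitz in $X_{-\rho}$. The equation $y'=\cA(\bar u(t))y$ has a propagator $U(t,s)$, strongly continuous on $X_r$. Its norms on $X_r$ and on $X_{r+1}$ are at most
\[
\exp\Big(C(1+M)t_*+C\sup_t\|\bar u(t)\|_{-\rho}\Big).
\]
For $y_0\in X_r$ and $\varphi\in L^\infty(X_r)$, Duhamel's formula gives the only solution in $L^\infty(X_r)\cap\mathrm{Lip}(X_{r-1})$ of $y'=\cA(\bar u)y+\varphi$, $y(0)=y_0$.
\end{lem}

\begin{proof}
Write $\cA_t=\cA(\bar u(t))$. Equip $X_r$ with $|y|_t^2=\re\langle\Sigma(\bar u(t))y,y\rangle_r$, and $X_{r+1}$ with $|(1-\cA_t)y|_t$. These norms differ from the original ones by a factor $e^{O(\|\bar u(t)\|_{-\rho})}$. Between the times $s$ and $t$ they change by a factor $e^{O(M|t-s|)}$.

For $\xi\ge1$, a Neumann series shows that $\xi-\cA_t$ is invertible from $X_{r+1}$ to $X_r$ and from $X_r$ to $X_{r-1}$. By $(A_3)$ and the Lumer--Phillips theorem, $e^{s\cA_t}$ has norm at most $e^{Cs}$ for both norms at time $t$. So the family $(\cA_t)$ is stable in both spaces, and it is continuous in $\cL(X_{r+1},X_r)$. Kato's theory \cite[Proposition 3.4, Theorems 4.1 and 5.1]{Kato} gives the propagator with these stability bounds. By density, Duhamel's formula solves the equation in $X_{r-1}$.

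For uniqueness, let $y_0=0$ and $\varphi=0$. Then $\tilde y=(1-\cA_t)^{-1}y$ lies in $L^\infty(X_{r+1})\cap\mathrm{Lip}(X_r)$ and solves $\tilde y'=\cA_t\tilde y+(1-\cA_t)^{-1}(\partial_t\cA_t)\tilde y$. The last operator is bounded on $X_r$. Gronwall's lemma applied to $|\tilde y|_t^2$ gives $\tilde y=0$.
\end{proof}

\subsection{Step 3: one switching interval}

Fix $T_0>0$ and numbers
\begin{equation}\label{mu}
0<\mu\le\min\Big\{\frac{L-1}{2L+1},\frac{r-b}{L}\Big\},\qquad\delta=\frac\mu6,\qquad k=\frac{4C_1}{\delta^2}.
\end{equation}
For $\varepsilon\in(0,1)$, let $\ell=\log(1/\varepsilon)$. We call a time $\theta$ \emph{adapted to $\varepsilon$} if $1/\ell\le\theta\le T_0$ and $\cC(\theta)\le e^{\sqrt\ell}$. For such a time, set
\begin{equation}\label{param}
\tau=k\theta,\qquad\lambda=\ell/\tau,\qquad N=\varepsilon^{-3/(2L+1)}.
\end{equation}
Then
\begin{equation}\label{N}
e^{-\lambda\tau}=\varepsilon,\qquad N^{-L}\le\varepsilon^{1+\mu},\qquad N^{L+1}\varepsilon^2\le\varepsilon^\mu,\qquad N\varepsilon\le\varepsilon^\mu .
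\end{equation}
For small $\varepsilon$ we have $1\le\lambda\le\ell^2\le N$, and $G\ge e^{-\lambda\theta}\cC(\theta)^{-2}\ge\varepsilon^{1/k}e^{-2\sqrt\ell}$. By the choice of $k$, all the norms in Lemma \ref{lem:G} are then at most
\[
\Gamma:=\varepsilon^{-\delta^2/3}.
\]
From now on, implicit constants may depend on $T_0$ and $\mu$. They do not depend on $\varepsilon$, $\theta$ or the amplitude $a$ below.

\begin{prop}\label{prop:step}
Let $\varepsilon$ be small enough, $\theta$ adapted to $\varepsilon$, and $a\in(0,1]$. Let $u$ be a solution on $[0,t_*]\subset[0,\tau]$ with $w=K_{\lambda,N}u$, whose initial state satisfies
\begin{equation}\label{hyp}
\|u_0\|_{-\rho}\le\varepsilon a,\qquad\|u_0\|_r\le\varepsilon^{-\delta}a .
\end{equation}
Then, on $[0,t_*]$,
\begin{equation}\label{concl}
\|u\|_{-\rho}\le\varepsilon^{1-\delta}a,\qquad\|u\|_r\le\varepsilon^{-\delta(1+\delta)}a,\qquad\|w\|+\|u'\|_{-\rho}\le\varepsilon^\delta a .
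\end{equation}
If $t_*=\tau$, then $u(\tau)$ satisfies \eqref{hyp} with $\varepsilon^{1+\delta}$ in place of $\varepsilon$. Finally, let $v_0=Q^{-1}\Pi u_0$ and let $U$ be the propagator of $\cA(u(t))$. Then $\|v_0\|_b\lesssim\varepsilon^{2\delta}a$ and, in $X_r$,
\begin{equation}\label{rep}
u(t)=Ge^{t(A-\lambda)}v_0+U(t,0)(u_0-Gv_0)+\int_0^tU(t,s)f(u(s))\,ds+O(\varepsilon^{2\delta}a).
\end{equation}
\end{prop}

\begin{proof}
By continuity, it suffices to argue on an initial interval where
\begin{equation}\label{boot}
\|u\|_{-\rho}\le\varepsilon^{1-\delta}a,\qquad\|u\|_r\le\varepsilon^{-2\delta}a,
\end{equation}
provided that we improve both bounds strictly.

\emph{Low modes.} Set $v=Q^{-1}\Pi u$, so that $w=-B^*v$. Applying $\Pi$ to \eqref{sys} and using \eqref{lyap}, we get
\[
v'=(A-\lambda)v+\varphi,\qquad\varphi=Q^{-1}\Pi\big(F(u)-Au\big).
\]
By $(A_2)$, $\|F(u)-Au\|_{-\rho-1}\lesssim\varepsilon^{2-2\delta}a$. Hence \eqref{bern} and \eqref{N} give
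\begin{equation}\label{phi}
\|\varphi\|_{-\rho}\lesssim\Gamma\varepsilon^{1+\mu-2\delta}a,\qquad\|\varphi\|_r\lesssim\Gamma\varepsilon^{\mu-2\delta}a .
\end{equation}
By Duhamel's formula, $v(t)-e^{t(A-\lambda)}v_0$ satisfies the same two bounds. In particular $\|v\|_{-\rho}\lesssim\Gamma\varepsilon a$ and $\|v\|_r\lesssim\Gamma\varepsilon^{-\delta}a$. By interpolation,
\begin{equation}\label{w}
\|w\|\lesssim\|v\|_b\lesssim\varepsilon^{(r-b)/L-2\delta}a\le\varepsilon^{\mu-2\delta}a .
\end{equation}

\emph{Weak norm.} We have $\Pi u=Qv$ and $\|(1-\Pi)u\|_{-\rho}\le N^{-L}\|u\|_r$. Therefore
\[
\|u(t)\|_{-\rho}\lesssim\big(\Gamma^2\varepsilon e^{-\lambda t}+\varepsilon^{1+\mu-3\delta}\big)a .
\]
For small $\varepsilon$ this improves the first bound in \eqref{boot}. At $t=\tau$ it gives $\|u(\tau)\|_{-\rho}\le\varepsilon^{1+\delta}a$.

By $(A_2)$ and $(A_3)$, $\|F(u)\|_{-\rho-1}\lesssim\|u\|_{-\rho}$ and $\|F(u)\|_{r-1}\lesssim\|u\|_r$. Interpolation yields $\|F(u)\|_{-\rho}\lesssim\varepsilon^{1-1/L-2\delta}a$. With \eqref{w}, this gives
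\begin{equation}\label{du}
\|u'\|_{-\rho}\lesssim\varepsilon^{\mu-2\delta}a .
\end{equation}

\emph{Strong norm.} The term $Bw$ need not belong to $X_r$, so it must be removed before Lemma \ref{lem:kato} can be used. Set $z=Gv$. By \eqref{lyap},
\[
z'=G\big((A-\lambda)v+\varphi\big)=Az+Bw+G\varphi .
\]
Since $v$ lies in the range of $\Pi$, the first expression gives
\[
\|z\|_r\lesssim\varepsilon^{-2\delta}a,\qquad\|z'\|_r\lesssim N\varepsilon^{-2\delta}a .
\]
Let $J(t)=(1-\cA(u(t)))^{-1}(1-A)$. In $\cL(X_r)$ we have $\|J-I\|\lesssim\|u\|_{-\rho}$ and $\|J'\|\lesssim\|u'\|_{-\rho}$. Since $\cA(u)Jz=Az+(J-I)z$, the function $y=u-Jz$ solves
\[
y'=\cA(u)y+f(u)+R,\qquad R=(J-I)(z-z')-J'z-G\varphi .
\]
By \eqref{N}, \eqref{boot}, \eqref{phi} and \eqref{du},
\[
\|R\|_r+\|(J-I)z\|_r\lesssim\big(N\varepsilon^{1-3\delta}+\varepsilon^{\mu-4\delta}+\varepsilon^{\mu-3\delta}\big)a\lesssim\varepsilon^{2\delta}a .
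\]
Also $z(t)=Ge^{t(A-\lambda)}v_0+O(\varepsilon^{\mu-3\delta}a)$ in $X_r$. By Lemma \ref{lem:kato} and \eqref{du}, $U$ is bounded uniformly in $\varepsilon$. Duhamel's formula for $y$ now gives \eqref{rep}.

It follows from \eqref{rep} that $\|u(t)\|_r\lesssim\Gamma^2\varepsilon^{-\delta}a+\int_0^t\|u\|_r$. By Gronwall's lemma, $\|u\|_r\lesssim\varepsilon^{-\delta-2\delta^2/3}a$. For small $\varepsilon$ this is at most $\varepsilon^{-\delta(1+\delta)}a$. This improves the second bound in \eqref{boot} and completes the proof.
\end{proof}

\subsection{Step 4: existence and continuation}

\begin{lem}\label{lem:exist}
Let $K\in\cL(X_{-\rho},\cU)$ and $w=Ku$. Every $u_0\in\cO$ is the initial state of a local solution. A solution on a bounded interval $[0,t_*)$ that is bounded in $X_r$, with $\|u\|_{r'}\le d_0/2$, can be continued beyond $t_*$.
\end{lem}

\begin{proof}
Let $\mathcal D\subset\cO$ be a closed ball of $X_r$ centered at $u_0$. Let $M$ bound $\|\cA(\bar u)u+f(\bar u)+BK\bar u\|_{r-1}$ for $u,\bar u\in\mathcal D$. Consider the set $\mathcal K$ of maps $\bar u:[0,t_*]\to\mathcal D$ that are $M$-Lipschitz in $X_{r-1}$ and satisfy $\bar u(0)=u_0$. It is convex and compact in $C^0([0,t_*];X_{-\rho})$. For $\bar u\in\mathcal K$ we solve
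\begin{equation}\label{lin}
u'=\cA(\bar u)u+f(\bar u)+BK\bar u,\qquad u(0)=u_0 .
\end{equation}
The function $\zeta=(1-\cA(\bar u))^{-1}BK\bar u$ is Lipschitz in $X_r$, uniformly on $\mathcal K$. By Lemma \ref{lem:kato}, the unique solution of \eqref{lin} is
\begin{equation}\label{duh}
u(t)=\zeta(t)+U(t,0)\big(u_0-\zeta(0)\big)+\int_0^tU(t,s)\big(f(\bar u)+\zeta-\zeta'\big)(s)\,ds .
\end{equation}
The vector $\zeta(0)$ does not depend on $\bar u$, and $\|U(t,0)y-y\|_r\lesssim t\|y\|_{r+1}$. By density, $u(t)\to u_0$ in $X_r$ as $t\to0$, uniformly on $\mathcal K$. So $\bar u\mapsto u$ maps $\mathcal K$ into itself if $t_*$ is small.

This map is continuous. Indeed, if $\bar u_n\to\bar u$ in $\mathcal K$, then $\cA(\bar u_n)\to\cA(\bar u)$ in norm, and $f(\bar u_n(t))\rightharpoonup f(\bar u(t))$ weakly in $X_r$. Hence every limit point of the images solves \eqref{lin}. Schauder's theorem gives a fixed point, which is continuous in $X_r$ by \eqref{duh}.

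For the last claim, $u$ is Lipschitz in $X_{r-1}$ up to $t_*$. Formula \eqref{duh} with $\bar u=u$ shows that it has a limit in $X_r$ at $t_*$. This limit lies in $\cO$, and we restart from it.
\end{proof}

\subsection{Step 5: proof of Theorem \ref{th1}}

Choose $\mu$ as in \eqref{mu}, with in addition $\mu\le(r-r')/L$. Let $\varepsilon_0$ be small, $\varepsilon_{n+1}=\varepsilon_n^{1+\delta}$ and $\ell_n=\log(1/\varepsilon_n)$. Given times $\theta_n$ adapted to $\varepsilon_n$, define $\tau_n,\lambda_n,N_n$ by \eqref{param}, and set $t_{n+1}=t_n+\tau_n$. This defines a switched feedback.

Let $a=\|u_0\|_r/\varepsilon_0\le1$; if $u_0=0$, take $a$ arbitrarily small. Then \eqref{hyp} holds with $\varepsilon=\varepsilon_0$. By Proposition \ref{prop:step} and induction, every solution satisfies \eqref{concl} with $\varepsilon=\varepsilon_n$ on $[t_n,t_{n+1})$, for as long as it exists. Interpolation gives $\|u\|_{r'}\le\varepsilon_n^{(r-r')/L-2\delta}a$, and so
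\begin{equation}\label{iter}
\|u(t)\|_{r'}+\|w(t)\|\le2\varepsilon_n^\delta a\qquad(t_n\le t<t_{n+1}).
\end{equation}
This is less than $d_0/2$ if $\varepsilon_0$ is small. By Lemma \ref{lem:exist}, solutions exist, and the maximal ones are defined up to $\lim t_n$. It remains to choose the $\theta_n$.

For (i), take $T_0$ with $\cC(T_0)<\infty$, and $\theta_n=T_0$. Then $t_n=nkT_0$ and $\ell_n=(1+\delta)^n\ell_0$. So \eqref{iter} gives \eqref{dexp}.

For (ii), take $T_0=T$ and set
\begin{equation}\label{theta}
\theta(\varepsilon)=\frac1\ell+\big|\{t>0:\cC(t)>e^{\sqrt\ell}\}\big| .
\end{equation}
Since $\cC$ is nonincreasing, $\cC(\theta(\varepsilon))\le e^{\sqrt\ell}$. Let $\Phi=2\log\log(e+\cC)$. The inequality $\cC(t)>e^{\sqrt{\ell_n}}$ implies $\Phi(t)>\log\ell_0+n\log(1+\delta)$, and it forces $t<1$ when $\ell_0$ is large. Hence
\begin{equation}\label{sum}
\sum_n\theta(\varepsilon_n)\le\sum_n\frac1{\ell_n}+\int_{\{t<1:\ \Phi(t)>\log\ell_0\}}\Big(1+\frac{\Phi(t)}{\log(1+\delta)}\Big)dt .
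\end{equation}
By \eqref{loglog}, this tends to $0$ with $\varepsilon_0$, so we may assume that it is at most $T/k$. Take $\theta_n=\theta(\varepsilon_n)$ for $n\ge1$, and choose $\theta_0\ge\theta(\varepsilon_0)$ so that $k\sum_n\theta_n=T$. These times are adapted and $t_n\to T$. Then \eqref{iter} gives \eqref{ft}.\qed

\subsection{Step 6: consequences of the spectral assumption}

\begin{lem}\label{lem:spec}
Assume $(A_4)$. Then $(A_1)$ holds, and $\log\cC(T)\lesssim T^{-1/(\alpha-1)}\log(2/T)$ for $T\le1$. Moreover $G=D+E$, where $D=\sum_nP_nGP_n$ commutes with $A$, and $E$ is bounded from $X_b$ to $X_r$ uniformly in $\lambda$.
\end{lem}

\begin{proof}
We have $\|P_nB\|\lesssim1$ and $\sum n^{-2\alpha b}<\infty$, so $B\in\cL(\cU,X_{-b})$. Write $B^*e^{tA}z=\sum c_ne^{i\omega_nt}$, where $\|c_n\|\simeq\|P_nz\|$. We use Ingham's inequality \cite{KL}: if the frequencies are separated by at least $4\pi/|I|$, then $\int_I\|\sum c_ne^{i\omega_nt}\|^2dt\simeq|I|\sum\|c_n\|^2$, with absolute constants. On a long fixed interval this gives admissibility.

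For the cost we follow Haraux \cite{Har}. Choose an integer $n_0\simeq T^{-1/(\alpha-1)}$ such that $|\omega_n-\omega_p|\ge8\pi/T$ whenever $n>n_0$ and $p\ne n$. Let $\varsigma=T/(4n_0)$. The filter
\[
c(t)\longmapsto c(t)-\frac1{2\varsigma}\int_{-\varsigma}^{\varsigma}e^{-i\omega_js}c(t+s)\,ds
\]
has $L^2$ norm at most $2$ and shortens the time interval by $\varsigma$ at each end. It multiplies $c_n$ by $1-\operatorname{sinc}(\varsigma(\omega_n-\omega_j))$. This factor is $0$ for $n=j$ and is $\gtrsim\varsigma^2$ otherwise. Fix $p\le n_0$, and apply the filters for all $j\le n_0$ with $j\ne p$. Ingham's inequality on $(T/4,3T/4)$ gives
\[
\|c_p\|^2+\sum_{n>n_0}\|c_n\|^2\le T^{-1}(C/\varsigma^2)^{2n_0}\int_0^T\|B^*e^{tA}z\|^2dt .
\]
Summing over $p$ proves the bound on $\cC(T)$.

By \eqref{entries}, the claim on $E$ reduces to the boundedness on $\ell^2$ of the matrix
\[
\frac{n^{\alpha r}p^{-\alpha b}}{|n-p|\max(n,p)^{\alpha-1}}\qquad(n\ne p).
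\]
Put $\nu=\alpha(1-r+b)>2\alpha b>1$. For $n\ge2p$ the entries are $O(n^{-\alpha(1-r)}p^{-\alpha b})$, and for $p\ge2n$ they are $O(p^{-\nu})$. Both parts are Hilbert--Schmidt. The remaining entries are $O(|n-p|^{-\nu})$, and Schur's test applies.
\end{proof}

\subsection{Step 7: proof of Theorem \ref{th2} and of Corollaries \ref{cor:exact} and \ref{cor:auto}}

\begin{proof}[Proof of Theorem \ref{th2}]
By Lemma \ref{lem:spec}, $(A_1)$ and \eqref{loglog} hold. Take $\mu$ as in \eqref{mu}, and define the feedback and $a$ as in the proof of Theorem \ref{th1}(ii). Proposition \ref{prop:step} again applies on each switching interval, for as long as the solution exists.

In its notation, $Dv_0=\Pi u_0-\Pi Ev_0$. Since $\|v_0\|_b\lesssim\varepsilon^{2\delta}a$, we obtain in $X_r$
\[
Ge^{tA}v_0=e^{tA}Dv_0+Ee^{tA}v_0=e^{tA}\Pi u_0+O(\varepsilon^{2\delta}a).
\]
Put $u_n=u(t_n)$. On $[t_n,t_{n+1}]$, formula \eqref{rep} becomes
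\[
u(t)=e^{(t-t_n)(A-\lambda_n)}\Pi_{N_n}u_n+U(t,t_n)(1-\Pi_{N_n})u_n+\int_{t_n}^tU(t,s)f(u(s))\,ds+O(\varepsilon_n^{2\delta}a).
\]
Gronwall's lemma gives
\begin{equation}\label{within}
\|u(t)\|_r\lesssim\|u_n\|_r+\varepsilon_n^{2\delta}a\qquad(t_n\le t\le t_{n+1}).
\end{equation}
Let $V_n=U(t_{n+1},t_n)(1-\Pi_{N_n})$. Since $e^{-\lambda_n\tau_n}\|u_n\|_r\le\varepsilon_n^{1-\delta}a$, we find
\[
u_{n+1}=V_nu_n+R_n,\qquad\|R_n\|_r\lesssim\tau_n\|u_n\|_r+\varepsilon_n^{2\delta}a .
\]
By Lemma \ref{lem:kato} and \eqref{concl}, $V_n$ has norm at most $\exp(C\tau_n+C\varepsilon_n^\delta)$ on $X_r$ and on $X_{r+1}$. These exponents are summable. So the products $V_{n,j}=V_{n-1}\cdots V_j$ are uniformly bounded on both spaces, and
\begin{equation}\label{disc}
u_n=V_{n,0}u_0+\sum_{j<n}V_{n,j+1}R_j .
\end{equation}
The discrete Gronwall lemma and \eqref{within} now give
\begin{equation}\label{unif}
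\|u(t)\|_r\lesssim\|u_0\|_r+\varepsilon_0^{2\delta}a,
\end{equation}
with a constant independent of $\varepsilon_0$. For small $\varepsilon_0$ this implies $\|u\|_r\le d_0/2$. By Lemma \ref{lem:exist}, solutions exist and the maximal ones are defined on $[0,T)$. The bound in \eqref{ft} and the convergence $w\to0$ follow from \eqref{unif} and \eqref{concl}.

It remains to prove that $u\to0$ in $X_r$. For $y\in X_{r+1}$, \eqref{bern} gives
\[
\|V_{n+1,j}y\|_r\lesssim N_n^{-1}\|V_{n,j}y\|_{r+1}\lesssim N_n^{-1}\|y\|_{r+1}.
\]
By density, $V_{n,j}\to0$ strongly on $X_r$ for each $j$. Since $\sum\|R_j\|_r<\infty$, dominated convergence in \eqref{disc} gives $\|u_n\|_r\to0$. We conclude with \eqref{within}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:exact}]
The time-reversed system $\partial_tu=-F(u)-Bw$ satisfies the same assumptions, with the same cost. Steer $u_0$ to $0$ in time $T/2$. Do the same for $u_1$ with the reversed system, and concatenate the two trajectories.
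\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:auto}]
Use \eqref{param} with $T_0=1$ and $\theta=\theta(\varepsilon)$ from \eqref{theta}. Apply Proposition \ref{prop:step} with $a=1$. The measured values satisfy $\varepsilon_{n+1}\le\varepsilon_n^{1+\delta}$, and \eqref{hyp} holds at each step. Since $\theta(\varepsilon)$ is nondecreasing in $\varepsilon$, the bound \eqref{sum} still holds and controls the total time. The proof of Theorem \ref{th2} then applies unchanged, and \eqref{unif} gives the estimate with $c=2\delta$.
\end{proof}

\section{Conclusion and perspectives}

For symmetrizable quasilinear systems with a skew-adjoint linearization, stabilization and local controllability follow from two independent facts: an energy estimate for the free equation, and the controllability of the linearization at the equilibrium. The $F$-equivalence connects them because it holds on a range of spaces wider than the order of the equation. Our proof leaves the following questions open.
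\begin{itemize}
\item Can the results reach $b=1/2$, which corresponds to boundary control of first-order systems, or the spaces $X_r$ with $r\le b$?
\item Do they extend to the general spectra and non-admissible control operators of \cite{HL}?
\item Is \eqref{loglog} sharp, and is the loss $r-r'$ in Theorem \ref{th1}(ii) necessary without $(A_4)$?
\end{itemize}

\appendix
\section{Appendix}

\subsection{Proof of Proposition \ref{prop:counter}}

Take $b=2/5$, $r=1/2$ and $\rho=3/5$. Choose the scale so that $X_r=\ell^2(\mathbb N^*;\mathbb C)$, with canonical basis $(e_n)$ and $Ae_n=i\omega_ne_n$, $\omega_n=n^{3/2}$. Set $Re_1=0$ and $\beta_1=1$. For even $n$, set
\[
Re_n=i\omega_ne_{n+1},\qquad Re_{n+1}=i\omega_ne_n,\qquad\beta_n=\beta_{n+1}=n^{3/4}.
\]
Let $Bw=w\sum\beta_ne_n$, $m(u)=\|u\|_{-1}^2$ and $F(u)=Au+m(u)Ru$. Then $(A_2)$--$(A_4)$ hold, with $\cA(u)=A+m(u)R$, $\Sigma=I$ and $f=0$. In this subsection $u_n$ denotes the $n$-th coordinate of $u$. Let $Ku=\sum k_nu_n$ with $(k_n)\in\ell^2$.

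\emph{A left eigenvector.} We claim that there are $s\in\mathbb C$ and a nonzero continuous linear form $\Xi$ on $X_{r-1}$ such that $\Xi(A+BK)=s\,\Xi$ on $X_r$. If $K=0$, take $\Xi(u)=u_1$. Otherwise consider
\[
\Delta(s)=\Big(1-\sum_{k_n\ne0}\frac{k_n\beta_n}{s-i\omega_n}\Big)\prod_{k_n\ne0}\Big(1-\frac s{i\omega_n}\Big).
\]
Since $\sum|k_n|\beta_n/\omega_n<\infty$, this is an entire function of order at most $2/3$. It is unbounded as $s\to+\infty$, so it has a zero $s$ by Hadamard's theorem. It does not vanish at $i\omega_n$ when $k_n\neq0$, so its first factor vanishes at $s$. Then $\Xi(u)=\sum_{k_n\ne0}k_nu_n/(s-i\omega_n)$ proves the claim.

\emph{A lower bound for $m$.} Suppose that every small $u(0)$ has a global solution with $\|u(t)\|_r\le Ce^{-\nu t}\|u(0)\|_r$, where $\nu>0$. Fix $T$ with $Ce^{-\nu T}\le1/2$, and $j$ with $\Xi(e_j)\ne0$. For large even $n$, take
\[
u(0)=a\big(e_j+(e_n-e_{n+1})/\sqrt2\big).
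\]
Then $\Xi(u)'=s\,\Xi(u)+O(a^3)$, and $\Xi(u(0))\to a\,\Xi(e_j)$ as $n\to\infty$. Fix $a>0$ small. Then $|\Xi(u)|$, and hence $\|u\|_{r-1}$, is bounded below on $[0,T]$ uniformly in large $n$. By interpolation, so is $m=m(u(t))$. Moreover $m'$ and $w$ are bounded uniformly in $n$.

\emph{An undamped mode.} Let $p=(u_n-u_{n+1})/\sqrt2$, $q=(u_n+u_{n+1})/\sqrt2$ and $\omega_\pm=(\omega_n\pm\omega_{n+1})/2$. Then
\[
p'=i(\omega_+-m\omega_n)p+i\omega_-q,\qquad q'=i(\omega_++m\omega_n)q+i\omega_-p+\sqrt2\beta_nw .
\]
It follows that
\[
(|p|^2)'=-2\omega_-\im(\bar pq)=\frac{\omega_-}{m\omega_n}\Big(\big(\re(\bar pq)\big)'-\sqrt2\beta_n\re(\bar pw)\Big).
\]
Here $\omega_-/\omega_n=O(1/n)$. Integrating by parts gives $|p(T)|^2=a^2+O(n^{-1/4})$. For large $n$ this contradicts $\|u(T)\|_r^2\le a^2/2$.\qed

\subsection{Proof of Corollary \ref{cor:ww}}

Write $u=(\eta,\psi)$, and let $F=(F_1,F_2)$ be the uncontrolled right-hand side of \eqref{ww}. Let $\pi_0$ denote the removal of the mean, which is applied to the second equation. Set
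\[
Z=\frac{\mathcal G(\eta)\psi+\eta_x\psi_x}{1+\eta_x^2},\qquad V=\psi_x-Z\eta_x,\qquad m=(1+\eta_x^2)^{-3/2}.
\]
Let $T_p$ be the paradifferential operator with symbol $p$, normalized so that $T_p=p(D_x)$ when $p$ does not depend on $x$. For real $p$, let $\widehat T_p=(T_p+T_p^*)/2$. We use three known facts.
\begin{itemize}
\item[(a)] For large $\sigma$, the map $(\eta,\psi)\mapsto\mathcal G(\eta)\psi$ is smooth from a neighborhood of $0$ in $\cX^\sigma$ to $H^{\sigma-1}$, and $\mathcal G(0)=|D_x|\tanh(h|D_x|)$ \cite{CrN,Lan}.
\item[(b)] For large $s$ and $u$ small in $\cX^s$, the good unknown $\tilde\psi=\psi-T_Z\eta$ satisfies
\begin{align*}
F_1&=\mathcal G(0)\tilde\psi-T_V\partial_x\eta+f_1,\\
F_2-T_ZF_1&=-g\eta+\kappa\partial_xT_m\partial_x\eta-T_V\partial_x\tilde\psi+f_2,
\end{align*}
with $\|f_1\|_{H^{s+1/2}}+\|f_2\|_{H^s}\lesssim\|u\|_{\cX^s}$. This is the paralinearization of \cite[Section 3]{ABZ}; for the periodic case see \cite{ABH} and \cite[Section 3]{Zhu}.
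\item[(c)] If $p$ has order $\nu$ and is bounded in $x$, then $T_p$ has order $\nu$, with norm controlled by the seminorms of $p$. If $p,q$ are real, of orders $\nu,\nu'$, and $W^{2,\infty}$ in $x$, then $\widehat T_p-T_{p+\partial_x\partial_\xi p/(2i)}$ has order $\nu-2$, and $\widehat T_p\widehat T_q-\widehat T_{pq}-\frac1{2i}T_{\{p,q\}}$ has order $\nu+\nu'-2$. These follow from the composition and adjoint rules in \cite{Met}.
\end{itemize}

\emph{The linear system.} Let $l=(g+\kappa m\xi^2)^{1/2}$. Let $q(\xi)$ be smooth, even and positive, and equal to $(|\xi|\tanh h|\xi|)^{1/2}$ for $|\xi|\ge1$. Let $l_0$ be the value of $l$ at $\eta=0$, and $\omega=l_0q$. Give $\cX^\sigma$ the equivalent norm
\[
\big\|\langle\omega(D_x)\rangle^{(2\sigma-1)/3}\big(l_0(D_x)\eta,\ q(D_x)\psi\big)\big\|_{L^2\times L^2},
\]
and take $X=\cX^\beta$. In these coordinates $A=\left(\begin{smallmatrix}0&\omega(D_x)\\-\omega(D_x)&0\end{smallmatrix}\right)$. So $A$ is skew-adjoint and $X_p=\cX^{\beta+3p/2}$ isometrically.

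The eigenvalues are $\pm i\omega(n)$, $n\ge1$, with eigenvectors $(1,\pm i)(c_+e^{inx}+c_-e^{-inx})$. We enumerate them with alternating signs. Since $\omega'(\xi)\simeq\xi^{1/2}$ on $[1,\infty)$, they satisfy $(A_4)$ with $\alpha=3/2$. The assumption on the profiles says exactly that $\|B^*z\|\simeq\|z\|$ on eigenvectors. Finally $r=2(s-\beta)/3\in(1/3,2/3)$, so we can choose $b>1/3$ and $\rho$ as in \eqref{expo}.

\emph{The nonlinear structure.} Since $X_{-\rho}\subset\cX^{\beta-1}$, fact (a) gives $(A_2)$. Put
\[
\mathsf L=\widehat T_l,\qquad\mathsf Q=q(D_x),\qquad\mathsf W=\widehat T_{\langle lq\rangle^{(2s-1)/3}},
\]
and define, on zero-mean pairs,
\[
\mathsf S(u)(y_1,y_2)=\pi_0\big(\mathsf{WL}y_1,\ \mathsf{WQ}(y_2-T_Zy_1)\big),\qquad
\mathsf P(u)=\pi_0\begin{pmatrix}-T_V\partial_x&\mathsf{LQ}\\-\mathsf{QL}&-T_V\partial_x\end{pmatrix}.
\]
These operators depend smoothly on $u\in X_{-\rho}$. The operator $\mathsf S(0)$ is an isometry from $X_r$ onto the zero-mean pairs in $L^2\times L^2$. For small $u$ and $j\in\{0,\pm1\}$, $\mathsf S(u)$ is an isomorphism from $X_{r+j}$ onto the zero-mean pairs in $H^{3j/2}\times H^{3j/2}$.

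Set $\cA=\mathsf S^{-1}\mathsf{PS}$ and $\Sigma=\mathsf S^*\mathsf S$. The off-diagonal part of $\mathsf P$ is skew-symmetric, and the symmetric part of $T_V\partial_x$ is bounded. This gives the first inequality in $(A_3)$.

By (c), $\mathsf L^2-(g-\kappa\partial_xT_m\partial_x)$ has order $0$. So, up to terms of size $O(\|u\|_{\cX^s})$ in $L^2$, fact (b) gives
\[
\mathsf S(u)F(u)=\pi_0\big(\mathsf{WLQ}\,\mathsf Q\tilde\psi-\mathsf{WL}T_V\partial_x\eta,\ -\mathsf{WQL}\,\mathsf L\eta-\mathsf{WQ}T_V\partial_x\tilde\psi\big).
\]
The symbol of $\mathsf W$ is a function of $lq$, so its Poisson bracket with $lq$ vanishes. By (c), $[\mathsf W,\mathsf{LQ}]$ and $[\mathsf W,\mathsf{QL}]$ therefore have order $s-1$. They act on $\mathsf Q\tilde\psi$ and $\mathsf L\eta$, which lie in $H^{s-1/2}$. The commutators of $T_V\partial_x$ with $\mathsf{WL}$ and $\mathsf{WQ}$ have orders $s+1/2$ and $s$, and $1-\pi_0$ is smoothing. Hence
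\[
\|\mathsf S(u)F(u)-\mathsf P(u)\mathsf S(u)u\|_{L^2}\lesssim\|u\|_{\cX^s}.
\]
This completes $(A_3)$ with $r'=r$.

\emph{Localized profiles.} By translation, assume that the interval contains $0$. Take an even smooth $\chi\not\equiv0$ supported in it with $\widehat\chi\ge0$, for instance the convolution square of an even bump function. Let $k_\beta$ have Fourier coefficients $\langle n\rangle^{-\beta}$. Then $\widehat{\chi k_\beta}(n)\simeq\langle n\rangle^{-\beta}$. The even function $\phi_1=\chi k_\beta$ and the odd function $\phi_2=\partial_x(\chi k_{\beta+1})$ satisfy the assumption.\qed

\subsection{Proof of Corollary \ref{cor:nls}}

Write $s=2n+1$. Take $A=i\Delta$, $Bw=\chi w$, $b=0$, $r=1/2$ and $\rho=3/4$. Give $X=\cU=H^{s-1}$ the norm $\|\langle\Delta\rangle^{-1/2}(1-\Delta)^{s/2}\cdot\|_{L^2}$, so that $\|\cdot\|_r=\|(1-\Delta)^{s/2}\cdot\|_{L^2}$. Since $X_{-\rho}=H^{s-5/2}$ and $s-5/2>1+d/2$, assumption $(A_2)$ holds.

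Let $H_{jj'}$ be the $2\times2$ blocks of the Hessian of $H$ at $(u,\nabla u)$. With adjoints and inner products taken in the real Hilbert space $L^2$, set
\[
\mathsf M=\sum_{|j|,|j'|\le1}(-\partial)^jT_{H_{jj'}}\partial^{j'},\qquad\mathsf H=1-\Delta+\tfrac12(\mathsf M+\mathsf M^*),\qquad\cA(u)=-i(\mathsf H-1).
\]
Define $\Sigma(u)$ by the quadratic form $\langle\mathsf H(i\mathsf H)^ny,(i\mathsf H)^ny\rangle_{L^2}$. Both $\cA$ and $\Sigma$ depend smoothly on $u\in W^{1,\infty}$, and $\Sigma(0)=I$. The operator $i\mathsf H$ is skew-symmetric for this form, which gives the first inequality in $(A_3)$.

If $u$ is small in $H^{s-1}\subset W^{3,\infty}$, then $\mathsf M-\mathsf M^*$ has order $0$. Bony's paralinearization theorem \cite{Bony,Met} gives
\[
\Big\|H_j(u,\nabla u)-\sum_{j'}T_{H_{jj'}}\partial^{j'}u\Big\|_{H^{s+1}}\lesssim\|u\|_{H^s}.
\]
So $(A_3)$ holds for every $r'\in[0,r)$.

Let $\cC_0$ be the control cost of the linear equation in $L^2$. It is finite in some time for every $\chi\not\equiv0$ \cite{Jaf,Kom92}. For a strip, Fourier expansion in the last $d-1$ variables reduces the observability inequality to that of an interval in the circle. Lemma \ref{lem:spec} with $\alpha=2$ then gives $\log\cC_0(T)\lesssim T^{-1}\log(2/T)$.

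We pass from $L^2$ to $X=H^{2n}$ as in \cite{EZ}. Take $\vartheta\in C_c^\infty(0,1)$, nonnegative and equal to $1$ on $[1/4,3/4]$, and set
\[
\mathsf G=\int_0^T\vartheta(t/T)e^{-tA}\chi^2e^{tA}dt\ \ge\ \cC_0(T/2)^{-2}\quad\text{on }L^2.
\]
Integration by parts shows that the $j$-th iterated commutator of $\mathsf G$ with $A$ has norm $O(T^{1-j})$. Hence $\mathsf G^{-1}$ is bounded on $H^{2n}$, with a norm that is polynomial in $1/T$ and $\cC_0(T/2)$ for bounded $T$. The control $\vartheta(t/T)\chi e^{tA}\mathsf G^{-1}z$ steers $0$ to $e^{TA}z$. So $\cC(T)$ obeys a polynomial bound of the same kind. This gives exact controllability in $X$ in general, and \eqref{loglog} for a strip.\qed

\end{document}
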